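\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb{Z}}

\title[Entropy of the hard-core model at every activity]{Computing entropy of the $\Z^2$ hard-core model at every activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a randomized algorithm which approximates the entropy and pressure of the hard-core model on $\Z^2$, and of the Ising antiferromagnet in any field, to within $\epsilon$ in time polynomial in $1/\epsilon$. There is no mixing hypothesis, critical points are included, and the degree of the polynomial is an absolute constant. We also prove that the phase transitions of these models are continuous, and that coexisting phases are always exponentially mixing.
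\end{abstract}

\maketitle

\section{Introduction}

No closed form is known for the entropy or pressure of the hard-core model on $\Z^2$. Much work has gone into approximating them efficiently, that is, to within $\epsilon$ in time polynomial in $1/\epsilon$. Gamarnik and Katz~\cite{GK}, building on Weitz~\cite{Weitz}, did this for small activity $\lambda$, and Pavlov~\cite{Pavlov} did it for $\lambda=1$ using differences of strip entropies. Marcus and Pavlov~\cite{MP} then showed that strong spatial mixing at exponential rate suffices for any nearest-neighbor Gibbs measure on $\Z^2$. For the hard-core model this holds, for instance, when $\lambda<2.538$~\cite{SSSY}. Sufficiently large $\lambda$ were treated by Adams, Brice\~no, Marcus and Pavlov~\cite{ABMP} and by Helmuth, Perkins and Regts~\cite{HPR}.

All of these methods inspect a region of diameter $O(\log(1/\epsilon))$, and so they depend on exponential decay of correlations. They cannot be expected to work at the phase transition, which is located numerically at $\lambda\approx3.796$~\cite{BET}. We know of no earlier efficient algorithm for activities near that value.

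Here we dispense with mixing hypotheses. We give a single randomized algorithm which takes any activity as input and efficiently approximates the pressure and the entropy (Theorem~\ref{main}). It applies equally to the Ising antiferromagnet at any temperature and field, and the exponent in its running time does not depend on the parameters. On the whole region of phase coexistence there is also an efficient deterministic algorithm (Corollary~\ref{det}).

The proof has two parts. We first show that these models are governed by one number $\tau\ge0$, a surface tension, which a strip of height $n$ determines to within $2000/n$ (Theorem~\ref{strips}). Boundary influence decays polynomially up to distance $1/\tau$, and exponentially within each phase beyond that distance (Theorem~\ref{decay}). It follows that the set of parameters with a unique Gibbs measure is closed, and that the order parameter vanishes continuously on approaching it (Corollary~\ref{cont}). We then sample exactly from a rectangle by splicing samples from two overlapping smaller rectangles. At scale $n$ this costs $(ne^{\tau n})^{O(1)}$ (Proposition~\ref{sampler}). Thus the cost becomes exponential only at scales where the error is exponentially small.

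Several of the ideas come from earlier work. Exchanging two configurations on their disagreement clusters goes back to van den Berg~\cite{vdB} and van den Berg and Steif~\cite{vdBS}; see also Sheffield~\cite{Sheffield}. Comparing crossings of a domain with crossings of its mirror image is a device from the study of planar random-cluster models~\cite{BDC,DST,DCT}. The dichotomy theorems of \cite{DST,DCT}, which also use crossing rates in strips, are the closest precedents for Section~\ref{sec:bounds}. Lubetzky and Sly~\cite{LS} used crossing estimates in a different way to sample the critical Ising ferromagnet in polynomial time.

\section{Background}

We write $\partial V$ for the set of sites outside $V\subset\Z^2$ with a neighbor in $V$, and $\|\cdot\|$ for the $\ell^\infty$ norm. A {\bf path} is a sequence of distinct sites, each adjacent to the next. In a {\bf $*$-path} diagonal steps are also allowed. A {\bf crossing} of a rectangle or horizontal strip is a path in it from the bottom row to the top row which meets those rows only at its ends. The letters $C,c$ denote positive absolute constants, which may change from line to line.

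\begin{definition}
Let $\lambda>0$ and $0\le\beta<1$. For finite $V$ and $\delta\in\{0,1\}^{\partial V}$, extend each $x\in\{0,1\}^V$ by $\delta$ and give it the weight
$$
\prod_{v\in V}\lambda^{x_v}\prod_{uv}\beta^{x_ux_v},
$$
where $uv$ runs over the edges meeting $V$, and $0^0=1$. The sum of the weights is the {\bf partition function} $Z_V^\delta$, and the normalized weights form a probability measure $\mu_V^\delta$. These measures make up the {\bf repulsive specification} with parameters $\lambda,\beta$.
\end{definition}

The case $\beta=0$ is the {\bf hard-core model}, and $0<\beta<1$ gives the Ising antiferromagnets. A measure is {\bf consistent on $D\subset\Z^2$} if, for every finite $V\subset D$, its conditional law on $V$ given the other sites is $\mu_V^\delta$, where $\delta$ is the configuration on $\partial V$. A {\bf Gibbs measure} is one that is consistent on $\Z^2$. The {\bf pressure} $P$ is the limit of $|V|^{-1}\log Z_V^\delta$ along growing squares. It does not depend on the boundary conditions.

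A site is {\bf even} or {\bf odd} according to the sum of its coordinates. The {\bf spin} $\sigma_v$ is $+$ if $v$ is even and $x_v=1$, or if $v$ is odd and $x_v=0$. Otherwise it is $-$. We describe configurations by their spins and order them sitewise. A plus path is a path of plus spins, and similarly for minus. Every symmetry of the lattice preserves the specification. The {\bf even symmetries}, which preserve the parity of sites, also preserve spins. The {\bf odd symmetries} interchange $+$ and $-$.

We use the following standard facts~\cite{GHM}. Each $\mu_V^\delta$ is positively associated (the FKG inequality), and is stochastically increasing in $\delta$. As $V$ grows, the measures $\mu_V^+$ and $\mu_V^-$ with constant boundary spins respectively decrease and increase to Gibbs measures $\mu^+$ and $\mu^-$. These are invariant under even symmetries and are interchanged by odd ones. Every Gibbs measure lies stochastically between them.

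In the same way, a horizontal strip with a constant spin on the row below it and a constant spin on the row above it has a {\bf minimal state}. This is the increasing limit of the measures on long rectangles with minus spins at the left and right. It is consistent on the strip and positively associated, and it is invariant under even horizontal translations and reflections in columns. The maximal state is defined using plus spins.

The Gibbs measure $\mu=\frac12(\mu^++\mu^-)$ is stationary. By \cite{GH} it is the only stationary Gibbs measure, although we do not need this. Since the symbol $0$ may be placed next to anything, $\mu$ is an equilibrium state~\cite[Chapter 4]{Ruelle}. Its {\bf entropy} per site therefore satisfies
\begin{equation}\label{entropy}
h(\mu)=P-\mu(x_u=1)\log\lambda-2\mu(x_u=x_v=1)\log\beta,
\end{equation}
where $uv$ is any edge and the last term is omitted if $\beta=0$.

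If $\nu$ is consistent on a finite set $V$, and $D$ is an increasing event depending on $S\subset V$, then
\begin{equation}\label{cluster}
\mu_V^-(D)\le\nu(D)\le\mu_V^-(D)+\nu(\text{a plus path joins $S$ to $\partial V$}).
\end{equation}
For the second inequality, reveal the sites joined to $\partial V$ by plus paths, together with their neighbors. The rest of $V$ then has a minus boundary.

All side lengths below are even. We write $R(m,n)$ for the rectangle $[1,m]\times[1,n]$ with plus spins above and below and minus spins at the left and right. Let $\mu_{m,n}$ be its measure, let $Z(m,n)$ be its partition function, and let
$$
q(m,n)=\mu_{m,n}(\text{there is no plus crossing}).
$$
The position of the rectangle is immaterial, since a reflection in a column moves it by one step. An odd symmetry carries $R(m,n)$ to $R(n,m)$, so $Z(m,n)=Z(n,m)$.

\begin{lemma}\label{easy}
The probability $q(m,n)$ is nondecreasing in $n$. Moreover, $q(km,n)\le q(m,n)^k$ for all $k\ge1$, and $q(n,n)\ge1/2$.
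\end{lemma}

\begin{proof}
A plus crossing of a taller rectangle contains one of its lowest $n$ rows, and the law of those rows is dominated by $\mu_{m,n}$. For the second claim, cut $R(km,n)$ into $k$ blocks. Given the other blocks, the law of each one dominates $\mu_{m,n}$. Finally, a quarter turn about the center of $R(n,n)$ is an odd symmetry preserving its boundary condition. So a plus crossing is exactly as likely as a minus path from the first column to the last, and these two events are disjoint.
\end{proof}

Consider $[1,m]\times[1,n]$ with a constant spin below, a constant spin above, and arbitrary spins at the sides, and let $Z$ be its partition function. We denote $\lim_m m^{-1}\log Z$ by $F(n)$ if the two constant spins are equal, and by $G(n)$ if they are opposite. The limits exist, and
\begin{equation}\label{sides}
|\log Z-mF(n)|\le2n\log(1+\lambda),
\end{equation}
with the same bound for $G$. Indeed, each site has $x_v=0$ with conditional probability at least $1/(1+\lambda)$. So the partition functions $Z_m$ with $x=0$ at the sides satisfy
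$$(1+\lambda)^{-n}Z_mZ_{m'}\le Z_{m+m'}\le Z_mZ_{m'},$$
and any other side condition gives $(1+\lambda)^{-2n}Z_m\le Z\le Z_m$. By symmetry, $F$ and $G$ do not depend on the position of the strip or on which spin is below. Both $F(n)/n$ and $G(n)/n$ tend to $P$.

\section{Strip bounds for repulsive Gibbs measures}\label{sec:bounds}

Let $M=[1,m]\times[1,n]$, with minus spins at the left and right. A {\bf lower end} $A$ is a finite set of states, each of which has a positive weight and determines spins on $[1,m]\times\{0\}$. An {\bf upper end} $B$ is defined likewise using row $n+1$. A triple consisting of a state of $A$, a configuration on $M$ and a state of $B$ is weighted by the product of the three weights. Let $Z(A,B)$ be the total weight and $\mu^{A,B}$ the resulting probability measure.

For example, the configurations on a further rectangle of width $m$, attached below $M$ and given its own boundary condition, form a lower end. We write $+$ and $-$ for the ends having one state, of weight $1$, with constant spins. We write $A\ge A'$ if the spins of every state of $A$ dominate those of every state of $A'$. Thus $+\ge A\ge-$ for all $A$.

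\begin{lemma}\label{exchange}
Suppose that $A\ge A'$ and $B\ge B'$, and let $N$ be the event that $M$ has no plus crossing. Then
\begin{equation}\label{cross-ratio}
\mu^{A,B}(N)\le\frac{Z(A,B')Z(A',B)}{Z(A,B)Z(A',B')}\le1.
\end{equation}
There is a procedure which takes independent samples from $\mu^{A,B'}$ and $\mu^{A',B}$, performs $O(mn)$ operations, and succeeds with probability
\begin{equation}\label{success}
\pi=\mu^{A,B}(N)\,\frac{Z(A,B)Z(A',B')}{Z(A,B')Z(A',B)}\ge\mu^{A,B}(N).
\end{equation}
Conditionally on success, its output has law exactly $\mu^{A',B'}$.
\end{lemma}

\begin{proof}
Using brackets for indicators, the weight of an edge $uv$ with $u$ even is
$$
\beta^{[\sigma_u=+]}+(1-\beta)[\sigma_u=+][\sigma_v=+].
$$
Expand this sum for every edge meeting $M$. Call the edge closed when the first term is chosen and open when the second is, and regard open as greater than closed. Equivalently, given the spins, open each such edge with two plus ends independently with probability $1-\beta$. We consider only extended configurations of positive weight.

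The {\bf variables} are these edges and the spins of $[1,m]\times[0,n+1]$, and an edge is adjacent to its endpoints. The weight of an extended configuration is a product of the two end weights and of factors which each involve one variable or two adjacent variables.

Given a pair of extended configurations, consider the connected components of the set of variables where they differ. An open edge never has a minus endpoint. Hence on each component one of the two configurations is the greater at every variable.

Call the pair separable if no component meets both row $0$ and row $n+1$. For a separable pair, exchange the upper states, and exchange the values on all components meeting row $n+1$. If just one of two adjacent variables lies in these components, then the two configurations agree at the other. So the product of the two weights is unchanged. The components are also unchanged, so the exchange is an involution on separable pairs. It turns a pair with ends $(A,B'),(A',B)$ into a pair with ends $(A,B),(A',B')$, and conversely.

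Every pair of the first kind is separable, since its two members are ordered in opposite ways on rows $0$ and $n+1$. This gives the upper bound in (\ref{cross-ratio}). In a pair of the second kind, the first member is the greater on any component meeting row $0$. So if the pair is not separable, its first member has a plus crossing. This gives the lower bound.

The procedure extends the two samples and performs the exchange. It succeeds if the first member of the new pair lies in $N$, and then it outputs the second member. Each pair of the second kind with first member in $N$ arises from exactly one input pair, which has the same weight. This gives both (\ref{success}) and the law of the output.
\end{proof}

Let
$$
\kappa(m,n)=\frac{Z(+,-)Z(-,+)}{Z(+,+)Z(-,-)},\qquad \tau_n=2(F(n)-G(n)).
$$
By (\ref{cross-ratio}) and the definitions,
\begin{equation}\label{kappa}
q(m,n)\le\kappa(m,n)\le1,\qquad \lim_{m\to\infty}m^{-1}\log\kappa(m,n)=-\tau_n.
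\end{equation}
For a row of spins $a$, regarded as an end with one state, (\ref{cross-ratio}) shows that $Z(a,+)/Z(a,-)$ lies between its values at $a=-$ and $a=+$. The quotient of these two values is $\kappa(m,n)$. So for every lower end $A$ and every set $D$ of its states,
\begin{equation}\label{ratio}
\kappa(m,n)\,\mu^{A,-}(D)\le\mu^{A,+}(D)\le\kappa(m,n)^{-1}\mu^{A,-}(D).
\end{equation}

Now apply the upper bound in (\ref{cross-ratio}), comparing constant ends with ends made of two extra rows followed by the same constant. Letting $m\to\infty$ gives
$$
2F(n+2)\le F(n)+F(n+4),\qquad 2G(n+2)\ge G(n)+G(n+4).
$$
Hence $F(n+2)-F(n)$ increases to $2P$, and $G(n+2)-G(n)$ decreases to $2P$. In particular, $\tau_n$ is nonnegative, nonincreasing and convex.

\begin{definition}
The {\bf surface tension} is $\tau=\lim_n\tau_n$.
\end{definition}

With this normalization, $\tau$ is the cost per unit length of two interfaces. To bound the rate of convergence, we show that plus and minus crossings cannot be almost certain to alternate.

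\begin{lemma}\label{seven}
Let $n\ge14$, $s=2\lfloor n/14\rfloor$ and $S_j=[js+1,(j+1)s]\times\{1\}$. Let $E$ be the event that, for each $0\le j\le6$, the strip $H=\Z\times[1,n]$ has a crossing starting in $S_j$ which is plus for even $j$ and minus for odd $j$. If $\nu$ is consistent on $H$, then $\nu(E)\le5/6$.
\end{lemma}

\begin{proof}
It suffices to prove the bound with all seven crossings confined to an arbitrarily large finite rectangle in $H$. Let $\Gamma_j$ and $\Gamma_j'$ be the leftmost and rightmost such plus crossings from $S_j$, when they exist. Define
\begin{align*}
E_1&=E\cap\{\Gamma_4\text{ reaches column }7s+1\},\\
E_2&=E\cap\{\Gamma_2'\text{ reaches column }0\},
\end{align*}
and $E_3=E\setminus(E_1\cup E_2)$.

We claim that $\nu(E_1)\le1-\nu(E)$. On $E$, the crossings $\Gamma_4$ and $\Gamma_6'$ are separated by a minus crossing. Fix disjoint possible values $\gamma,\gamma'$ for them, with $\gamma$ reaching column $7s+1$, and let $U$ be the set of sites of $H$ strictly between the two. The event $\{\Gamma_4=\gamma,\ \Gamma_6'=\gamma'\}$ depends only on sites outside $U$. So the measure $\nu'$ obtained by conditioning on it is consistent on $U$. We will show that
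\begin{equation}\label{along}
\nu'(U\text{ contains a minus crossing})\le\nu'(\text{a plus path in $H$ joins $\gamma'$ to $\gamma$}).
\end{equation}
The event on the right is incompatible with $E$, so summing over $\gamma,\gamma'$ will prove the claim.

The left side of (\ref{along}) is at most the probability $\alpha$ of a minus crossing in $U$ with plus spins on $\gamma\cup\gamma'$ and minus spins on rows $0$ and $n+1$. Let $g$ be the reflection in the vertical line halfway between columns $7s$ and $7s+1$. This is an odd symmetry. So $\alpha$ is also the probability of a plus crossing in $gU$, under the measure $\nu''$ with minus spins on $g\gamma\cup g\gamma'$ and plus spins on rows $0$ and $n+1$.

The bottom row of $gU$ lies to the right of $\gamma'$. Let $W_0$ be the set of sites which can be reached from that row by paths in $gU\setminus\gamma$. Then $W_0$ does not meet row $n$. Otherwise it would contain a crossing which starts between $\gamma$ and $g\gamma$ and avoids both, and so separates them. This is impossible, because $\gamma$ crosses the line of reflection and hence meets $g\gamma$.

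Put $W=W_0\cap U$. This set avoids rows $1$ and $n$, and is a union of connected components of $U\cap gU$. Therefore
$$\partial W\subset\gamma\cup\gamma'\cup g\gamma\cup g\gamma'.$$
Any crossing in $gU$ starts to the right of $\gamma'$ and must hit $\gamma$ in order to leave $W_0$. So it contains a path from $\gamma'$ to $\gamma$ whose interior sites lie in $W$. Let $J$ be the event, depending only on $W$, that some such path has all its interior sites plus. Let $\delta$ be the boundary condition on $W$ which is plus on $\gamma\cup\gamma'$ and minus elsewhere. The spins on $\partial W$ are at most $\delta$ under $\nu''$, and at least $\delta$ under $\nu'$. Thus
$$
\alpha\le\nu''(J)\le\mu_W^\delta(J)\le\nu'(J),
$$
which proves (\ref{along}) and the claim. Interchanging left and right, and using $\Gamma_0$ and $\Gamma_2'$, we also get $\nu(E_2)\le1-\nu(E)$.

On $E_3$, the crossings $\Gamma_2'$ and $\Gamma_4$ and a minus crossing between them all lie in the square $[1,n]^2$, since $7s\le n$. Condition on the leftmost and rightmost plus crossings of this square. The law of the sites between them dominates their law in the square with plus spins at the sides and minus spins above and below. That square is the image of $R(n,n)$ under an odd translation. So by Lemma~\ref{easy}, a minus crossing between the two has conditional probability at most $1/2$. Altogether $\nu(E)\le2(1-\nu(E))+1/2$, as required.
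\end{proof}

\begin{lemma}\label{middle}
Let $n\ge14$. Give $[1,m]\times[1,3n]$ minus spins at the sides and opposite constant spins above and below. The probability that its middle $n$ rows have no plus crossing is at least $\frac1{42}e^{-53m/n}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the minimal state of the corresponding strip, and apply Lemma~\ref{seven} to its middle third. One of the seven events has probability at most $41/42$. Since $s$ is even, so do all its translates by multiples of $s$.

Suppose first that this event concerns plus crossings. At most $1+14m/n$ of the segments cover columns $1,\dots,m$. By the FKG inequality, the probability that no plus crossing starts in any of them is at least $42^{-1-14m/n}$.

Suppose instead that it concerns minus crossings. Reflection in the midline of the strip is an odd symmetry which carries $\nu$ to the maximal state. So under the maximal state, and hence under $\nu$, the probability that a plus crossing ends in a given reflected segment is at most $41/42$. The same bound follows.

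Finally, $\nu$ dominates the measure on the rectangle, and $14\log42<53$.
\end{proof}

\begin{theorem}\label{strips}
For all $\lambda,\beta$ and all even $n\ge28$,
$$
0\le P-\frac{F(n+2)-F(n)}2\le\frac{250}{n^2}\qquad\text{and}\qquad0\le\tau_n-\tau\le\frac{2000}n.
$$
For all even $m$ and all even $n\ge84$,
\begin{equation}\label{qbound}
q(m,n)\ge e^{-m(\tau+C/n)}.
\end{equation}
\end{theorem}

\begin{proof}
Let $k\ge r\ge14$ be even. We apply the lower bound in (\ref{cross-ratio}) twice, always with minus spins at the sides, and let $m\to\infty$.

First let $M$ have height $2r$. Take $A=+$ and $B'=-$. Let $A'$ be $k$ rows with plus spins below, and let $B$ be $r$ rows with minus spins above. Lemma~\ref{middle} applies to $\mu^{A,B}$, and $M$ contains the middle third. So
$$
G(2r)+G(3r+k)-G(3r)-G(2r+k)\ge-53/r.
$$
Next let $M$ have height $r$, and take $A'=B'=-$. Let $A$ be $r$ rows with minus spins below, and let $B$ be $k$ rows with minus spins above. On its lowest $3r$ rows, $\mu^{A,B}$ is dominated by the measure with minus spins below and plus spins above. So Lemma~\ref{middle} gives
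$$
F(2r)+F(r+k)-F(2r+k)-F(r)\ge-53/r.
$$
Letting $k\to\infty$, we obtain
\begin{equation}\label{slopes}
G(3r)-G(2r)\le rP+53/r,\qquad F(2r)-F(r)\ge rP-53/r.
\end{equation}

By convexity, $\frac12(F(n+2)-F(n))\ge P-53/r^2$ for all $n\ge2r$. Together with (\ref{slopes}), this gives $\tau_{2r}-\tau_{3r}\le212/r$. Since $\tau_n$ is convex, $\tau_{2r}-\tau_{4r}\le424/r$. Summing over $r,2r,4r,\dots$ yields $\tau_{2r}-\tau\le848/r$. The first two assertions follow by taking for $r$ the largest even number with $2r\le n$.

For the last assertion, let $r\ge28$ be even. Apply (\ref{ratio}) with $M$ the top third of $R(m,3r)$. With Lemma~\ref{middle}, this gives
$$
q(m,3r)\ge\tfrac1{42}\,\kappa(m,r)\,e^{-53m/r}.
$$
Replace $m$ by $jm$, use $q(m,3r)\ge q(jm,3r)^{1/j}$, and let $j\to\infty$. By (\ref{kappa}),
$$
q(m,3r)\ge e^{-m(\tau_r+53/r)}\ge e^{-m(\tau+2053/r)}.
$$
Since $q(m,n)$ is nondecreasing in $n$, (\ref{qbound}) follows.
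\end{proof}

We can now describe the decay of correlations. Write $Q_n=[-n+1,n]^2$.

\begin{theorem}\label{decay}
For all $\lambda,\beta$ and all sites $u,v$,
\begin{equation}\label{exp}
\mu^-(\text{a plus $*$-path joins $u$ to $v$})\le e^{-\tau\|u-v\|}.
\end{equation}
For $1\le k\le n$ and every increasing event $D$ depending on $Q_k$,
\begin{equation}\label{poly}
\mu_{Q_n}^+(D)-\mu_{Q_n}^-(D)\le C\big(k(\tau+1/n)\big)^c.
\end{equation}
\end{theorem}

\begin{proof}
By symmetry, it suffices to prove (\ref{exp}) for minus $*$-paths under $\mu^+$, when $u$ and $v$ are at horizontal distance $r=\|u-v\|\ge1$. We may also confine the path to a fixed finite box. Let $p$ be the probability of this event in the minimal state of a strip of height $n$ which contains the box and has plus spins above and below.

Reflect the event repeatedly in the columns through $u$, $v$ and their images. If at most $m/r+2$ suitable consecutive images occur, then a minus $*$-path joins columns $1$ and $m$. In that case the rectangle between those columns has no plus crossing. The minimal state dominates $\mu_{m,n}$ on this rectangle, so the FKG inequality gives $p^{m/r+2}\le q(m,n)$. Letting $m\to\infty$ and using (\ref{kappa}), we find $p\le e^{-r\tau_n}\le e^{-r\tau}$. As the strip grows to $\Z^2$, every limit point of the minimal states is a Gibbs measure, and so is dominated by $\mu^+$. Our event is decreasing, so (\ref{exp}) follows.

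For (\ref{poly}), let $r$ be even with $84\le r\le1/\tau$, where $1/0=\infty$. Change the boundary of $Q_{2r}$ from minus to plus one side at a time, in the order top, bottom, left, right. At each step, the band of $r$ rows or columns along the side being changed avoids $Q_r$. Its two short sides carry the same constant spin. So (\ref{ratio}) applies after a symmetry, which is odd in the last two steps. Hence every event depending on $Q_r$ satisfies
$$
\mu^+_{Q_{2r}}(\,\cdot\,)\ge\kappa(4r,r)^4\mu^-_{Q_{2r}}(\,\cdot\,)\ge c\,\mu^-_{Q_{2r}}(\,\cdot\,),
$$
by (\ref{kappa}) and (\ref{qbound}). The two laws on $Q_r$ are therefore at total variation distance at most $1-c$.

Let $\omega(n)$ be the left side of (\ref{poly}), which is nonincreasing in $n$. If $r>k$, the conditional probability of $D$ given the sites outside $Q_{r-1}$ is a function of the spins in $Q_r$. Its maximum and minimum differ by at most $\omega(r-1)$. Thus $\omega(2r)\le(1-c)\omega(r-1)$. Apply this for each power $r$ of $4$ with $\max(84,k+1)\le r\le\min(n/2,1/\tau)$. There are at least $-\log_4(k(\tau+1/n))-C$ of these, which gives (\ref{poly}).
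\end{proof}

\begin{corollary}\label{cont}
The Gibbs measure is unique if and only if $\tau=0$. The set of $(\lambda,\beta)$ where it is unique is closed in $(0,\infty)\times[0,1)$. If it is unique at $(\lambda_0,\beta)$, then at $(\lambda,\beta)$ every site $v$ satisfies
$$
\mu^+(\sigma_v=+)-\mu^-(\sigma_v=+)\le C\,|\log(\lambda/\lambda_0)|^c.
$$
\end{corollary}

\begin{proof}
If $\tau=0$, then (\ref{poly}) gives $\mu^+=\mu^-$. Suppose that $\tau>0$. By (\ref{exp}) and the Borel--Cantelli lemma, $\mu^-$-almost surely there is no infinite plus path, and only finitely many plus $*$-circuits surround the origin. By planar duality there is then an infinite minus path. By symmetry $\mu^+$ has no such path, so $\mu^+\ne\mu^-$.

Each $\tau_n$ is continuous in $(\lambda,\beta)$ by (\ref{sides}), and $\tau_n\to\tau$ uniformly by Theorem~\ref{strips}. So $\tau$ is continuous and its zero set is closed.

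Let $t=|\log(\lambda/\lambda_0)|$, which we may assume lies in $(0,1]$. Both $F(n)$ and $G(n)$ are $n$-Lipschitz in $\log\lambda$. So at $(\lambda,\beta)$ we have $\tau\le\tau_n\le2000/n+4nt$ for all even $n\ge28$, and hence $\tau\le Ct^{1/2}$. Now let $n\to\infty$ in (\ref{poly}), with $k=1$.
\end{proof}

Thus uniqueness always implies that boundary influence decays at a polynomial rate with absolute constants. Non-uniqueness always implies, by (\ref{cluster}) and (\ref{exp}), that the marginals of $\mu^\pm_{Q_n}$ converge to those of $\mu^\pm$ exponentially fast.

\section{Computation of entropy for repulsive Gibbs measures}

Throughout this section $\lambda$ and $\beta$ are rational, and $b\ge2$ bounds the number of bits needed to write them. We can now state our main result.

\begin{theorem}\label{main}
There is a randomized algorithm which, given $\lambda>0$, $0\le\beta<1$ and $0<\epsilon<1/2$, runs in time $(b/\epsilon)^C$ and returns two numbers. With probability at least $3/4$, they are within $\epsilon$ of $P$ and $h(\mu)$ respectively. The constant $C$ is absolute.
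\end{theorem}

\begin{remark}
{\rm The algorithm is not told $\tau$, or whether the Gibbs measure is unique. Taking medians of $O(\log(1/\delta))$ runs reduces the probability of failure to $\delta$.}
\end{remark}

The same estimates will give the following. For the hard-core model it applies to every $\lambda>5.3506$, by~\cite{BCGRT}.

\begin{corollary}\label{det}
Fix $\lambda,\beta$ for which the Gibbs measure is not unique. Then upper and lower bounds on $P$ and $h(\mu)$, accurate to within $\epsilon$, can be computed deterministically in time polynomial in $1/\epsilon$.
\end{corollary}

We need three preliminary results. The first says how well a tall rectangle approximates the infinite system. Put
$$
\Delta(n)=\min\big\{(\tau+1/n)^c,\ ne^{-\tau n/2}\big\},
$$
where $c\le1$ is an exponent for which (\ref{poly}) holds.

\begin{lemma}\label{accuracy}
Let $\ell\ge n\ge28$ be even, and let $D$ be an increasing event depending on the sites $u=(n/2,\ell/2)$ and $v=u+(1,0)$. Then
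\begin{align*}
\big|P-\tfrac12(F(n+2)-F(n))\big|&\le C\Delta(n),\\
|\mu_{n,\ell}(D)-\mu^-(D)|&\le C\Delta(n)+4\cdot2^{-\ell/(2n)}.
\end{align*}
\end{lemma}

\begin{proof}
The first error is at most $250/n^2<1/2$ by Theorem~\ref{strips}. We show that it is also at most $\theta=8ne^{-\tau(n-1)}$, for which we may assume $\theta\le1/2$. Apply (\ref{cross-ratio}) with $M$ of height $n$ and $A'=B'=-$. Let $A$ and $B$ consist of $2$ and $k$ rows with minus boundary spins. Then $\mu^{A,B}$ is dominated by $\mu^-$. By (\ref{exp}), a plus crossing of $M$ starts at any given site with probability at most $\theta$. So $\mu^{A,B}(N)\ge(1-\theta)^m$ by the FKG inequality. Letting $m\to\infty$ and then $k\to\infty$ gives
$$F(n+2)-F(n)-2P\ge\log(1-\theta)\ge-2\theta.$$

For the second error, note that the square $Q=u+Q_{n/2}$ lies in $R(n,\ell)$, so $\mu_{n,\ell}(D)\ge\mu_Q^-(D)$. The difference $\mu^-(D)-\mu_Q^-(D)$ is at most $C(\tau+1/n)^c$ by (\ref{poly}). It is at most $8ne^{-\tau n/2}$ by (\ref{cluster}) and (\ref{exp}).

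In the other direction, apply (\ref{cluster}) to the whole rectangle. It bounds $\mu_{n,\ell}(D)-\mu^-(D)$ by the probability that a plus path joins $u$ or $v$ to the top or bottom. To reach a given one of these, the path must cross $\lfloor\ell/(2n)\rfloor$ disjoint squares of side $n$. By Lemma~\ref{easy}, each square has a plus crossing with conditional probability at most $1/2$, given everything outside it.
\end{proof}

Let $K(m)=1$ for $m\le300$, and $K(m)=e^{\tau m}$ for $m>300$.

\begin{proposition}\label{sampler}
There is an algorithm which, given even $m\le n$, produces an exact sample from $\mu_{m,n}$ in expected time $(bnK(m))^C$.
\end{proposition}

\begin{proof}
Since $R(m,n)$ and $R(n,m)$ are related by a symmetry, we may always turn a rectangle so that its width is its shorter side. If $m\le300$, we compute the partition function and sample row by row with a transfer matrix of bounded size. This takes expected time $(bn)^C$.

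Otherwise, let $n'$ be the least even number with $n'\ge2n/3$, and let $k=2n'-n$. Then $n/3\le k<n'\le3n/4$. Use Lemma~\ref{exchange} with $M$ the middle $k$ rows of $R(m,n)$ and $A=B=+$. Let $A'$ and $B'$ be the parts of $R(m,n)$ below and above $M$. Both $\mu^{A,B'}$ and $\mu^{A',B}$ are copies of $\mu_{m,n'}$, while $\mu^{A',B'}=\mu_{m,n}$. So we draw two independent samples from $\mu_{m,n'}$ recursively, apply the procedure, and repeat with fresh samples until it succeeds. The output has law $\mu_{m,n}$. By (\ref{success}) and Wald's identity, the expected time satisfies
\begin{equation}\label{time}
T(m,n)\le q(m,k)^{-1}\big(2T(m,n')+(bn)^C\big).
\end{equation}

Each step of the recursion multiplies the area by at most $3/4$, so there are $O(\log n)$ steps. As long as $n\ge3m$, the shorter side does not change, and $q(m,k)\ge q(m,m)\ge1/2$ by Lemma~\ref{easy}. After these steps the area is less than $3m^2$. The shorter sides $m_0,m_1,\dots$ of the remaining rectangles thus satisfy $m_j^2\le3m^2(3/4)^j$, and so $\sum_jm_j\le Cm$. The overlap in the $j$th of these rectangles has height at least $m_j/3$. By (\ref{qbound}), its factor $q^{-1}$ in (\ref{time}) is at most $Ce^{\tau m_j}$. The product of all the factors $2q^{-1}$ is therefore at most $n^Ce^{C\tau m}$.
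\end{proof}

\begin{proposition}\label{counting}
There is a randomized algorithm which, given even $m\le n$ and $0<\delta<1/2$, runs in expected time $(bnK(m)/\delta)^C$. With probability at least $1-\delta$, it returns $\log Z(m,n)$ to within $\delta$.
\end{proposition}

\begin{proof}
For $m\le300$, use the transfer matrix. Otherwise, in the notation of the last proof, (\ref{success}) says that
$$
\log Z(m,n)=2\log Z(m,n')-\log Z(m,k)+\log\pi-\log q(m,k).
$$
Unfolding this through $O(\log n)$ levels expresses $\log Z(m,n)$ as a signed sum of $L\le n^C$ terms, counted with multiplicity. Each term is the logarithm either of a partition function of width at most $300$, or of a probability $p$. By (\ref{qbound}), each such $p$ is at least $c/K(m)$. By Proposition~\ref{sampler}, we can perform independent trials with success probability exactly $p$.

To estimate $p$, count the number $Y$ of trials needed for $r$ successes. Then $pY/r$ has mean $1$ and variance at most $1/r$. Take $r=\lceil CL^3/\delta^3\rceil$. By Chebyshev's inequality, $\log(r/Y)$ is within $\delta/(2L)$ of $\log p$ with probability at least $1-\delta/L$. We evaluate every logarithm to within $\delta/(2L)$ and add the results. The expected number of trials for each term is $r/p$, which gives the stated running time.
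\end{proof}

When the Gibbs measure is unique we have $K\equiv1$. So both of these algorithms run in expected polynomial time on the entire uniqueness set, including its boundary.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta=c_0\epsilon/b$, where $c_0$ is a small absolute constant. We first describe a run of the algorithm at a given even width $n\ge128$.

Let $\ell=2\lceil Cnb/\eta\rceil$. Estimate $\log Z(n,\ell)$ and $\log Z(n+2,\ell)$ by Proposition~\ref{counting}, and divide by $\ell$. Since $Z(n,\ell)=Z(\ell,n)$, (\ref{sides}) shows that this gives $F(n)$ and $F(n+2)$ to within $\eta$. Next, by averaging samples from Proposition~\ref{sampler}, estimate to within $\eta$ the $\mu_{n,\ell}$-probabilities of the three events
$$\{\sigma_u=+\},\qquad\{\sigma_v=+\},\qquad\{\sigma_u=\sigma_v=+\},$$
with $u,v$ as in Lemma~\ref{accuracy}. The $\mu^-$-probabilities of these events determine the two probabilities in (\ref{entropy}) by fixed affine formulas.

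For any $\delta$, we can arrange that all five estimates are this accurate with probability at least $1-\delta$, in expected time
\begin{equation}\label{run}
\big(bnK(n+2)/(\eta\delta)\big)^C.
\end{equation}
In that case we call the run correct. The logarithms in (\ref{entropy}) are $O(b)$. So by Lemma~\ref{accuracy}, a correct run yields $P$ and $h(\mu)$ to within $Cb(\eta+\Delta(n))$. This is at most $\epsilon$ if $\Delta(n)\le\eta$ and $c_0$ is small enough.

We claim that there is a power of two $n_*\ge128$ with
\begin{equation}\label{width}
n_*\le\eta^{-C_1},\qquad K(n_*+2)\le\eta^{-C_1},\qquad\Delta(n)\le\eta\ \text{ for all }n\ge n_*,
\end{equation}
where $C_1$ is absolute. Let $t=\frac12\eta^{1/c}$, with $c$ as in the definition of $\Delta$. If $\tau\le t$, let $n_*$ be the least power of two which is at least $\max(128,1/t)$. Then $\tau n_*\le128$, and $(\tau+1/n)^c\le\eta$ for $n\ge n_*$. If $\tau>t$, let $n_*$ be the least power of two which is at least
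$$\max\Big(128,\ \frac4\tau\log\frac4{t\eta}\Big).$$
Then either $n_*=128$ or $\tau n_*\le C\log(1/\eta)$. For $n\ge n_*$ we have $ne^{-\tau n/2}\le(4/\tau)e^{-\tau n/4}\le\eta$. In both cases (\ref{width}) holds.

It remains to manage without knowing $n_*$. Let $J$ be the number of powers of two between $128$ and $\eta^{-C_1}$, and let $\delta=1/(8J)$. By (\ref{run}) and (\ref{width}), the run at width $n_*$ has expected time at most $T_0=(b/\epsilon)^{C_2}$, with $C_2$ absolute. The algorithm starts a run at each of the $J$ widths and abandons any run that exceeds time $8T_0$. It returns the answer of the widest run that finishes, or zero if none does.

With probability at least $7/8$, all $J$ runs would be correct if allowed to finish. By Markov's inequality, the run at width $n_*$ finishes with probability at least $7/8$. When both events occur, the answer comes from a correct run of width at least $n_*$, and so it is accurate to within $\epsilon$.
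\end{proof}

\begin{proof}[Proof of Corollary~\ref{det}]
By Corollary~\ref{cont}, $\tau>0$. A positive lower bound for $\tau$ can be found by evaluating $\tau_n-2000/n$ for increasing $n$. We can then choose $n=O(\log(1/\epsilon))$ with $\Delta(n)\le\eta$. At this width, the partition functions and probabilities needed in a run can be computed exactly with transfer matrices, in time $2^{O(n)}\ell^{O(1)}$. Adding and subtracting the error bound gives upper and lower bounds.
\end{proof}

Finally, consider any nearest-neighbor interaction on two symbols with the same symmetric edge weights $w$ in both directions. If $w(0,1)=0$, or if $w(0,0)=w(1,1)=0$, there are at most two admissible configurations. Otherwise we may assume that $w(0,0),w(0,1)>0$. Since all sites have the same degree, the interaction is then equivalent to one of the form we have used, with $\beta=w(0,0)w(1,1)/w(0,1)^2$. For $\beta\ge1$ this is the Ising ferromagnet in a uniform field, and the algorithm of Jerrum and Sinclair~\cite{JS}, applied to a torus of side $O(1/\epsilon)$, approximates its pressure. Theorem~\ref{main} covers $\beta<1$. So the pressure of every such interaction with rational weights can be approximated in randomized polynomial time.

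\begin{remark}
{\rm We have not tried to make the exponent in Theorem~\ref{main} small, and we do not know whether randomness can be avoided at critical points. Corollary~\ref{cont} shows that every transition between uniqueness and coexistence is continuous. It does not show that the hard-core model has only one such transition.}
\end{remark}

\end{document}
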